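\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\begin{center}{\large\bf ON THE SPECTRAL GEOMETRY OF\\[0.5em]
NORMAL PROJECTIVE VARIETIES}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Fubini--Study Laplacian on a normal projective variety with
arbitrary singularities. The first two terms of the classical heat trace
expansion remain valid. If the curvature is not square integrable, we
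determine the exact mean order of the remainder in terms of the distribution
of the scalar curvature. As a consequence, the spectrum detects singularities
of codimension two. In particular, a singular normal projective surface is
never isospectral to a closed Riemannian manifold. The main tool is a lower
bound for the heat trace which holds for every metric on a closed surface of
negative Euler characteristic.
\end{abstract}

\section{Introduction}
On a closed Riemannian manifold $M$ of dimension $2n$ with scalar curvature $S$,
the remainder
\begin{equation}\label{R}
R(t):=\Tr e^{-t\Delta}-(4\pi t)^{-n}\Bigl(\vol M+\frac t6\int_M S\Bigr)
\end{equation}
is $O(t^{2-n})$ as $t\to0$. On a singular space one expects further terms, and
one would like to know whether they reveal the singularities. The most natural
singular spaces are algebraic varieties. Their metrics contain metric horns of
different orders, nested inside each other, and no local models are available in
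general. Already for a single horn an explicit functional calculus is lacking,
as Lesch and Peyerimhoff point out in \cite{LP}.

In this paper $X\subset\CP^N$ is an irreducible normal variety of dimension
$n\ge2$. We give its regular part $M$ the Fubini--Study metric, and $\Delta$ is
the Friedrichs Laplacian on functions. There is no further assumption on the
singularities. We compare the following mean of the remainder with a curvature
integral:
\[
\bar R(t):=\int_0^t(4\pi\tau)^{n-1}R(\tau)\,\frac{d\tau}\tau,\qquad
J(t):=\int_M\min\bigl(|S|,\,tS^2\bigr).
\]
We show that $J(t)=O(t^\delta)$ for some $\delta>0$ and that
$|R(t)|\le Ct^{1-n}(J(t)+t)$. Our main result (Theorem \ref{main}) is that the
singular contributions cannot cancel:
\[
C^{-1}J(t)\ \le\ \bar R(t)\ \le\ C\,J(t)\qquad
\text{for small $t$, if } S\notin L^2(M).
\]
Thus $R(t)=O(t^{2-n})$ holds if and only if $S\in L^2(M)$. We also show that
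$S\notin L^2(M)$ as soon as the singular set has codimension two. For surfaces
this gives
\[
X\text{ is smooth}\quad\Longleftrightarrow\quad R(t)\text{ is bounded as }t\to0 .
\]

The difficulty is the lower bound. Inside a horn, $X$ is close to the product of
$\C^{n-1}$ with an algebraic curve. The contribution to $R$ then depends on the
heat kernel of this curve at {\em all} times, and the curve is essentially
arbitrary. We do not compute this contribution. We determine its sign, using
the inequality
\begin{equation}\label{ineq}
\int_0^t\Bigl(\Tr e^{-\tau\Delta_F}-\frac{\area F}{4\pi\tau}-\frac{\chi(F)}6\Bigr)
\frac{d\tau}\tau\ \ge\ 0\qquad(t>0).
\end{equation}
It holds for every Riemannian metric on a closed surface $F$ with $\chi(F)<0$,
and it appears to be new.

Section 2 collects heat kernel estimates, and Section 3 proves \eqref{ineq}.
Section 4 describes where the curvature of $X$ is large. Section 5 contains the
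proof of the main theorem, and Section 6 its spectral consequences.

Some remarks on earlier work are in order. Heat trace asymptotics on cones go
back to Cheeger \cite{Che}; Suleymanova \cite{Su} investigated which conic
singularities they detect. Horns and cusp edges over a smooth cross section are
treated by Br\"uning \cite{B} and by Gell-Redman and Swoboda \cite{GS}. For
algebraic {\em curves}, whose singularities are conic, Br\"uning and Lesch
\cite{BL} obtained a complete expansion and used it to detect singular points.
In higher dimensions the basic result is the bound
$\Tr e^{-t\Delta}\le Ct^{-n}$ of Li and Tian \cite{LT}, and the existence of an
expansion is posed as a problem by Grieser and Lesch \cite{GL}. The preprint
\cite{Pl} addresses that problem for isolated hypersurface singularities; we do
not use it. We know of no earlier theorem which detects general non-conic
singularities spectrally.

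Deforming a surface conformally to constant curvature while a spectral invariant
changes monotonically is an idea of Osgood, Phillips and Sarnak \cite{OPS}. Our
deformation is different from theirs. It approximates an obstacle problem by the
exponential penalization used by Berman \cite{Be}. For small perturbations of the
flat plane, a sign related to \eqref{ineq} was found in \cite{FWW}.

We do not construct a full asymptotic expansion. Nor do we detect singularities
with square integrable curvature, such as the vertex of a cone of dimension
$n\ge3$ over a smooth variety.

\bigskip
\noindent{\large\bf List of Notations}

\medskip\noindent
\begin{tabular}{ll}
$H_M(t,p,q)$ & minimal (Dirichlet) heat kernel of $M$; always $\Delta\ge0$\\
$A$, $S$, $\kappa$ & second fundamental form, scalar curvature, Gau{\ss} curvature\\
$B(p,r)$, $B_M(p,r)$ & ball in the ambient space, intrinsic ball in $M$\\
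$f\lesssim g$, $f\asymp g$ & $f\le Cg$, resp.\ $f\lesssim g\lesssim f$
\end{tabular}

\section{Heat kernel estimates}
For a Riemannian manifold $M$ of dimension $2n$ we put
\[
E_M(t,p):=H_M(t,p,p)-(4\pi t)^{-n}\Bigl(1+\frac t6S(p)\Bigr),\qquad
e_M(t,p):=\int_0^t(4\pi\tau)^{n-1}E_M(\tau,p)\frac{d\tau}\tau .
\]
The normalization is such that $e_{Z\times\C^{n-1}}=e_Z$ for a complex curve $Z$.

Let $M$ be the regular part of a variety in $\C^N$ or $\CP^N$. The {\em regularity
radius} $\rho_M(p)=\rho(p)$ is the supremum of all $r$ such that the closed
intrinsic ball of radius $r$ about $p$ is compact and $|A|\le1/r$ on it. In
$\CP^N$ we also require $r\le1$ and consider only $t\le1$.

The function $\rho$ is $1$-Lipschitz for the intrinsic distance, and
$\rho\le1/|A|$. Near $p$, $M$ is a holomorphic graph of slope at most $1$ over a
ball of radius $c\rho(p)$ in $T_pM$. By Cauchy's estimates $M$ therefore has
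bounded geometry at the scale $\rho(p)$ near $p$; in particular
$|\nabla^jA|\lesssim\rho^{-1-j}$. Conversely, a graph of bounded slope over a ball
of radius $r$ has $\rho\gtrsim r$ at its centre. For a variety of degree at most
$D$ we shall also use Lelong's bound $\vol(M\cap B(p,r))\lesssim Dr^{2n}$.

We need three standard facts.
\begin{enumerate}
\item Suppose that
$\|f\|_{2n/(2n-1)}\le C(\|df\|_1+r^{-1}\|f\|_1)$ for all $f\in C_0^\infty(M)$.
Then, by Nash's argument and \cite{Gr},
\begin{equation}\label{gauss}
H_M(t,p,q)\lesssim t^{-n}\exp\bigl(-d_M(p,q)^2/Ct\bigr),\qquad t\le r^2.
\end{equation}
By \cite{MS} this applies to subvarieties of $\C^N$ with $r=\infty$ and to
subvarieties of $\CP^N$ with $r=1$ (cf.\ \cite{LT}).
\item If \eqref{gauss} holds, $\Omega\subset M$ is open and
$B_M(p,\ell)\subset\Omega$ with $\ell^2\ge t$, the maximum principle gives
\begin{equation}\label{loc}
0\le H_M(t,p,p)-H_\Omega(t,p,p)\lesssim t^{-n}e^{-\ell^2/Ct}.
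\end{equation}
\item If \eqref{gauss} holds and $M$ has bounded geometry at the scale $\rho$ near
$p$, then \eqref{loc} and the local heat expansion \cite{Gi} give, for $t\le\rho^2$,
\begin{equation}\label{exp}
E_M(t,p)=\frac{t^2}{(4\pi t)^n}\Bigl(
\frac{5S^2-2|\Ric|^2+2|{\rm Rm}|^2-12\Delta S}{360}+O(t\rho^{-6})\Bigr).
\end{equation}
\end{enumerate}
Using \eqref{exp} for $t\le\rho^2$ and \eqref{gauss} for $t\ge\rho^2$, we obtain
\begin{equation}\label{bound}
|E_M(t,\cdot)|\lesssim t^{1-n}\min(\rho^{-2},t\rho^{-4}),\qquad
|e_M(t,\cdot)|\lesssim w_t(\rho):=\rho^{-2}\log(1+t\rho^{-2}).
\end{equation}

\begin{lemma}\label{lip}
Let $g,g'$ be measurable, locally uniformly elliptic metrics on a manifold
$\Omega$ with $(1+\eps)^{-1}g\le g'\le(1+\eps)g$, $\eps\le1$. Then their Dirichlet
Laplacians satisfy $\|e^{-t\Delta}-e^{-t\Delta'}\|\lesssim\eps$ on $L^2(\Omega)$,
with a constant depending only on the dimension.
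\end{lemma}
\begin{proof}
By scaling we may take $t=1$. Let $q,q'$ be the energy forms and $m,m'$ the
$L^2$-products. Let $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$, and put
$u'=(\lambda+\Delta')^{-1}f$, $v=(\lambda+\Delta)^{-1}f-u'$. Then
\[
q(v,v)+\lambda m(v,v)=(q'-q)(u',v)+\lambda(m'-m)(u',v)-(m'-m)(f,v).
\]
The modulus of the left side is $\gtrsim Q:=q(v,v)+|\lambda|m(v,v)$. That of the
right side is $\lesssim\eps|\lambda|^{-1/2}\|f\|Q^{1/2}$. Hence
$\|v\|\lesssim\eps\|f\|/|\lambda|$. Now integrate against $e^\lambda$ over the
boundary of this region.
\end{proof}

\section{An inequality for closed surfaces}
For $\sigma,t>0$ let $b(\sigma,t):=\sigma\min(\sigma t,12)/192\pi$. This function
increases with $\sigma$.

\begin{lemma}\label{CY}
On a complete surface $F$ with $\kappa\ge-\sigma$ one has
\[
E_F(t,p)\ \ge\ b(\sigma,t)-\frac{\kappa(p)+\sigma}{12\pi}.
\]
\end{lemma}
\begin{proof}
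By scaling, let $\sigma=1$. The comparison theorem of Cheeger and Yau \cite{CY}
bounds $H_F(t,p,p)$ from below by its value on the hyperbolic plane,
\[
h(t)=\frac1{2\pi}\int_0^\infty e^{-t(r^2+1/4)}\,r\tanh(\pi r)\,dr .
\]
We have $\tanh\pi r=1-2/(e^{2\pi r}+1)$ and
$\int_0^\infty r\,dr/(e^{2\pi r}+1)=1/48$. Hence
$4\pi t\,h(t)\ge e^{-t/4}(1-t/12)$. For $t\le12$ this is at least
$1-t/3+t^2/48$. For $t\ge12$ we use $4\pi t\,h(t)>0\ge1-t/3+t/4$. In both cases
$h(t)\ge1/4\pi t-1/12\pi+b(1,t)$.
\end{proof}

Thus $E_F$ is positive at the points where $\kappa$ attains a negative minimum.
We shall enlarge the metric in such a way that, up to a small error, it changes
only at such points. For a closed surface let $\Psi(t):=\int_Fe_F(t,\cdot)$. By
the Gau{\ss}--Bonnet theorem this is the left side of \eqref{ineq}.

\begin{theorem}\label{surf}
Let $(F,g)$ be a closed surface all of whose components have negative Euler
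characteristic. Then $\Psi(t)\ge0$ for all $t>0$. Moreover, for every
$\sigma_*>0$ and every smooth $\eta:F\to[0,1]$,
\begin{equation}\label{quant}
\Psi(t)\ \ge\ \frac{b(\sigma_*,t)}{\sigma_*+\|\Delta\eta\|_\infty}
\int_F\eta\,(-\kappa-\sigma_*)\,dA .
\end{equation}
\end{theorem}
\begin{proof}
Taking $\eta=0$ shows that it suffices to prove \eqref{quant}.

Under a variation $\dot g=2\dot\varphi g$ the Laplacian varies by
$-2\dot\varphi\Delta$. Hence $\Tr e^{-\tau\Delta}-\area F/4\pi\tau$ varies by
$-2\tau\partial_\tau\int\dot\varphi\,(H_F(\tau,p,p)-1/4\pi\tau)\,dA$. The bracket
tends to $\kappa/12\pi$ as $\tau\to0$. Integration in $\tau$ gives
\begin{equation}\label{var}
\dot\Psi(t)=-2\int_F\dot\varphi\,E_F(t,\cdot)\,dA .
\end{equation}

Choose $\sigma_1>\sigma_*$ with $f:=\kappa+\sigma_1>0$. Choose
$\sigma_0\in(0,\sigma_*)$ so small that the conformal metric $e^{2\psi}g$ of
constant curvature $-\sigma_0$ has $\psi>0$. For $\nu>2$ and
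$\sigma\in[\sigma_0,\sigma_1]$ consider
\begin{equation}\label{pen}
\Delta\varphi+\kappa+\sigma e^{2\varphi}-fe^{(2-\nu)\varphi}=0 .
\end{equation}
The nonlinearity increases strictly from $-\infty$ to $+\infty$. By the method of
sub- and supersolutions there is a unique smooth solution $\varphi_\sigma$. It
depends smoothly on $\sigma$ by the implicit function theorem, and
$\varphi_{\sigma_1}=0$.

We mark the data of $g_\sigma=e^{2\varphi_\sigma}g$ by the index $\sigma$ and write
$\alpha_\sigma$ for its area. Equation \eqref{pen} says that
$\kappa_\sigma+\sigma=fe^{-\nu\varphi_\sigma}>0$. The function
$v=-\partial_\sigma\varphi_\sigma$ solves
\[
\Delta_\sigma v+\bigl(2\sigma+(\nu-2)(\kappa_\sigma+\sigma)\bigr)v=1 .
\]
Therefore $v>0$, $\varphi_\sigma\ge0$, and
$\int(\kappa_\sigma+\sigma)v\,dA_\sigma\le\alpha_\sigma/(\nu-2)$. Since
$2\int v\,dA_\sigma=-\partial_\sigma\alpha_\sigma$, formula \eqref{var} and
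Lemma \ref{CY} yield
\[
\partial_\sigma\Psi_\sigma(t)=2\int_Fv\,E_\sigma(t,\cdot)\,dA_\sigma
\ \ge\ -b(\sigma,t)\,\partial_\sigma\alpha_\sigma-\frac{\alpha_\sigma}{6\pi(\nu-2)} .
\]
As $\alpha_\sigma$ decreases with $\sigma$, we conclude
\begin{equation}\label{integrated}
\Psi(t)\ \ge\ \Psi_{\sigma_0}(t)+b(\sigma_*,t)(\alpha_{\sigma_*}-\area F)
-\frac{\sigma_1\alpha_{\sigma_0}}{6\pi(\nu-2)} .
\end{equation}

For $\varphi=\varphi_{\sigma_*}$ we have
$\kappa+\Delta\varphi\ge-\sigma_*e^{2\varphi}$ and
$0\le\varphi\le e^{2\varphi}-1$. Consequently
\[
\int\eta(-\kappa-\sigma_*)\,dA\le\int\bigl(\varphi\,\Delta\eta
+\sigma_*(e^{2\varphi}-1)\bigr)dA
\le(\sigma_*+\|\Delta\eta\|_\infty)(\alpha_{\sigma_*}-\area F).
\]

Finally let $\nu\to\infty$. For $\sigma=\sigma_0$ the function $\psi$ is a
subsolution of \eqref{pen}, and $\psi+Ce^{-\nu\min\psi}$ is a supersolution. So the
last term in \eqref{pen} is exponentially small in $\nu$, and elliptic regularity
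gives $\varphi_{\sigma_0}\to\psi$ in $C^\infty$. Hence $\alpha_{\sigma_0}$ stays
bounded. Moreover $\Psi_{\sigma_0}(t)$ converges to the value for $e^{2\psi}g$,
which is nonnegative by Lemma \ref{CY}. Now \eqref{quant} follows from
\eqref{integrated}.
\end{proof}

\begin{cor}
For every metric on a closed connected surface with $\chi<0$, the spectral zeta
function is negative on $(-1,0)$.
\end{cor}
\begin{proof}
For $-1<z<0$ we have
$\Gamma(z)\zeta(z)=\int_0^\infty t^z\Psi'(t)\,dt=-z\int_0^\infty t^{z-1}\Psi(t)\,dt$.
This is positive, because $\Psi\ge0$ and $\Psi(t)\sim t\int\kappa^2/60\pi$ as
$t\to0$. On the other hand $\Gamma(z)<0$.
\end{proof}

\section{The curvature of a normal variety}
We normalize the holomorphic sectional curvature of $\CP^N$ to be $4$. The
Gau{\ss} equation gives $S=4n(n+1)-|A|^2$ and $\Ric\le2(n+1)g$. In particular
$|\Ric|\le|S|+C$. On bounded parts of an affine chart, the Euclidean and the
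Fubini--Study versions of $|A|$ are comparable. So we may work in $\C^N$.

Let $M\subset\C^N$ be the regular part of an $n$-dimensional variety. For a linear
subspace $W$ of codimension $n$, the {\em polar variety} $P_W$ is the closure of
$\{p\in M\mid T_pM\cap W\ne0\}$. For almost all $W$ it is empty or of pure
dimension $n-1$, with degree bounded in terms of that of $M$. Crofton's formula,
applied to the Gau{\ss} map, gives (cf.\ Langevin \cite{La})
\begin{equation}\label{crofton}
\int_{M\cap B}|A|^2=c\int\vol_{2n-2}(P_W\cap B)\,dW
\end{equation}
for Borel sets $B$. Together with Lelong's monotonicity formula for $P_W$ this has
three consequences:
\begin{itemize}
\item $r^{2-2n}\int_{M\cap B(p,r)}|A|^2$ is nondecreasing in $r$;
\item $|A|^2$ is integrable on the regular part of $X$;
\item on an affine algebraic curve, $\int|A|^2$ is bounded in terms of the degree.
\end{itemize}

\begin{lemma}\label{eps}
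There are $\eps_0,C_0>0$ with the following property. Let $M$ be the regular part
of $X$ and let $s$ be small, or let $M$ be the regular part of an affine algebraic
curve which is smooth in $B(p,C_0s)$. If $p$ is a singular point of $X$, or if
$\rho(p)\le s$, then
\[
\int_{M\cap B(p,C_0s)}|A|^2\ \ge\ \eps_0s^{2n-2}.
\]
\end{lemma}
\begin{proof}
First let $p\in\Sing X$. For almost every $W$, the projection along $W$ makes a
neighborhood of $p$ a finite branched covering of a ball. Suppose $p\notin P_W$.
After shrinking, the covering is unbranched outside the image of $\Sing X$. This
image has codimension at least two, so its complement is simply connected. Since
$X$ is irreducible at $p$, the covering has one sheet and $X$ is smooth at $p$, a
contradiction. Thus almost every $P_W$ contains $p$. The claim follows from
\eqref{crofton} and Lelong's bound $\vol(P_W\cap B(p,s))\gtrsim s^{2n-2}$.

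Now let $\rho(p)\le s$. We use the familiar point selection argument. Starting
from $q=p$, replace $q$ by a point $q'\in B_M(q,4\rho(q))$ with
$\rho(q')<\rho(q)/2$, as long as there is one. All these points lie within
distance $8s$ of $p$. If the process does not stop, they converge to a singular
point, and the first case applies.

Otherwise we reach $q$ with $u:=\rho(q)\le s$ and $\rho\ge u/2$ on $B_M(q,4u)$. The
closed intrinsic ball of radius $2u$ is then compact. By the definition of $\rho$
it contains a point with $|A|>1/2u$. Since $|\nabla A|\lesssim u^{-2}$ there, we
get $\int_{M\cap B(q,4u)}|A|^2\gtrsim u^{2n-2}$. Monotonicity allows us to replace
$u$ by $s$.
\end{proof}

\begin{prop}\label{distr}
If $X$ is singular, there are a rational number $a>2$ and an integer $k\ge0$ such
that, as $s\to0$,
\[
\vol\{|A|\ge1/s\}\ \asymp\ \vol\{\rho\le s\}\ \asymp\ s^a\log^k(1/s).
\]
If $\dim\Sing X=n-2$, then $a\le4$.
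\end{prop}
\begin{proof}
By Lemma \ref{eps}, the semialgebraic function $|A|$ is unbounded. By \cite{CLR},
the volumes in a semialgebraic family are polynomials in subanalytic functions of
the parameter and their logarithms. Hence
$\vol\{|A|\ge1/s\}\asymp s^a\log^k(1/s)$ for some $a$ and $k$. Since $|A|^2$ is
integrable, $a>2$.

Let $p_1,\dots,p_m$ be points as in Lemma \ref{eps} such that the balls
$B(p_j,C_0s)$ are disjoint. Each ball meets $M$ in volume $\lesssim s^{2n}$. So for
small $c$ the set $\{|A|<c/s\}$ carries at most half of the lower bound in the
lemma. Therefore
\begin{equation}\label{count}
m\,s^{2n-2}\lesssim\int_{\{|A|\ge c/s\}}|A|^2\lesssim s^{a-2}\log^k(1/s).
\end{equation}
A maximal family of such points in $\{\rho\le s\}$ gives
$\vol\{\rho\le s\}\lesssim ms^{2n}\lesssim s^a\log^k(1/s)$. The reverse inequality
follows from $\rho\le1/|A|$.

If $\dim\Sing X=n-2$, we can choose $m\gtrsim s^{4-2n}$ singular points. Then
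\eqref{count} forces $a\le4$.
\end{proof}

In particular $S\in L^2(M)$ if and only if $a>4$, and
\begin{equation}\label{J}
J(t)\asymp\begin{cases}
t^{a/2-1}\log^k(1/t),&2<a<4,\\
t\log^{k+1}(1/t),&a=4,\\
t,&a>4.
\end{cases}
\end{equation}

To locate the horns we use Mostowski's Lipschitz stratifications \cite{Mo}. Locally,
$X$ has a stratification $X=X^n\supset X^{n-1}\supset\cdots$ by analytic sets,
$\dim X^j\le j$, with the following extension property (\cite{Mo}, \cite{Pa}). Let
$X^{j-1}\subset Y\subset X^j$ be closed. Let a vector field on $Y$ be tangent to
the strata, bounded by $1$, and have Lipschitz constant $\Lambda$. Then it extends
to a vector field on $X$ which is tangent to the strata and has Lipschitz constant
$C(1+\Lambda)$. Here Lipschitz constants refer to the ambient distance.

\begin{lemma}\label{fields}
There is a compact set $\Sigma$, $\Sing X\subset\Sigma\subset X$, with
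$\vol\{p\in M\mid\dist(p,\Sigma)<d\}\lesssim d^4$ and the following property. If
$d$ is small, $q\in X$ and $\dist(q,\Sigma)\ge d$, then there is a complex
subspace $V\subset T_qX$ of dimension $n-1$ such that every unit vector of $V$
extends to a tangent vector field on $X\cap B(q,d/C)$ with Lipschitz constant at
most $C/d$.
\end{lemma}
\begin{proof}
Cover $X$ by finitely many open sets, each relatively compact in a chart with a
stratification as above. Let $\Sigma$ be the union of $\Sing X$ and of the parts
of the sets $X^{n-2}$ lying in slightly larger compact sets. Then $\Sigma$ is
covered by $O(d^{4-2n})$ balls of radius $d$, which gives the volume bound.

Let $C_1$ be a large constant. If $\dist(q,X^{n-1})\ge d/C_1$, take any $V$. For
$v\in V$ apply the extension property to $Y=X^{n-1}\cup\{q\}$ and to the field
which equals $v$ at $q$ and vanishes elsewhere.

Otherwise there is $q'\in X^{n-1}\setminus X^{n-2}$ with $|q-q'|<d/C_1$. Apply the
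property in the same way to $Y=X^{n-2}\cup\{q'\}$ and to the vectors of a unitary
basis of $T_{q'}X^{n-1}$. The values of the extensions at $q$ differ from this
basis by $O(1/C_1)$. Let $V$ be their span, and take complex linear combinations.
\end{proof}

\section{The remainder of the heat trace}
We first localize Theorem \ref{surf} to algebraic curves. The constants will not
depend on how degenerate the curve is.

\begin{prop}\label{curve}
There are $c,C,L_0>0$, depending only on $N$ and $D$, with the following property.
Let $Z\subset\C^N$ be an algebraic curve of degree at most $D$ which is smooth in
$B(0,10\ell)$. Let $t=s^2$, $L\ge L_0$ and $L_0Ls\le\ell$. Let $\phi:Z\to[0,1]$ be
supported in $B(0,2\ell)$, with Lipschitz constant $\Lambda$ for the ambient
distance. Then
\[
\int_Z\phi\,e_Z(t,\cdot)\ \ge\ \frac c{s^2}\int_{\{\rho_Z\le2s\}}\phi\
-\ C\int_{Z\cap B(0,3\ell)}\bigl(\Lambda Ls+1_{\{\rho_Z\ge Ls/2\}}\bigr)\,w_t(\rho_Z).
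\]
\end{prop}
\begin{proof}
Put $r=Ls$. The total curvature of $Z$ is bounded. So by Lemma \ref{eps}, for each
$u\le r$ the set $Y_u=\{\rho_Z\le u\}\cap B(0,3\ell)$ is covered by a bounded
number of balls of radius $Cu$ centred in $Y_u$. In particular
\begin{equation}\label{small}
\area Y_{2s}\lesssim s^2 .
\end{equation}
By merging the balls for $u=r$ we find $r'\in[r,Cr]$ and boundedly many points
$q_j\in Y_r$, at mutual distance at least $10r'$, with
$Y_r\subset\bigcup B(q_j,r'/4)$. We keep only those $j$ for which $B(q_j,2r')$
meets the support of $\phi$. For these, $\rho_Z>r$ on
$B(q_j,5r')\setminus B(q_j,r'/4)$. Let $\eta_j$ be a cut-off function supported in
$B(q_j,2r')$ and equal to $1$ on $B(q_j,r')$.

Cut $Z$ along a transversal sphere about $q_j$ of radius between $3r'$ and $4r'$.
Close each boundary circle of the inner part by a surface of genus two. Every
component of the inner part has a boundary, so every component of the resulting
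closed surface $F_j$ has negative Euler characteristic.

After rescaling by $1/r$, the parts of $Z$ in the annuli have bounded area and
bounded geometry. They therefore form a precompact family in the $C^\infty$
topology. Hence the sphere and the metrics on the caps can be chosen so that the
complement of $Z\cap B(q_j,r'/2)$ in $F_j$ has area $\lesssim r^2$ and uniformly
bounded geometry at the scale $r$. By a partition of unity, $F_j$ satisfies the
Sobolev inequality needed for \eqref{gauss}. Now \eqref{loc} on the support of
$\eta_j$, and \eqref{exp} on that of $1-\eta_j$, give
\begin{equation}\label{close}
\int_Z\eta_j\,e_Z(t,\cdot)=\Psi_{F_j}(t)+O(t/r^2).
\end{equation}

By Theorem \ref{surf}, $\Psi_{F_j}(t)\ge0$. Suppose that $B(q_j,r'/4)$ contains a
point $p$ with $\rho_Z(p)\le2s$. By Lemma \ref{eps},
$\int_{Z\cap B(p,2C_0s)}|\kappa|\gtrsim1$. Let $\eta$ be a standard ambient cut-off
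function, equal to $1$ on this ball and supported in $B(p,4C_0s)$. Since $Z$ is
minimal, $\|\Delta\eta\|_\infty\lesssim s^{-2}$. Moreover $\int\eta\lesssim s^2$ and
$\kappa\le0$. Thus \eqref{quant}, with $\sigma_*$ a small multiple of $s^{-2}$,
gives $\Psi_{F_j}(t)\ge c_1>0$. The constant $c_1$ is independent of $L$.

Let $\phi_j$ be the maximum of $\phi$ on the closure of $B(q_j,2r')$, and write
\[
\phi=\sum\phi_j\eta_j+\sum(\phi-\phi_j)\eta_j+\phi\Bigl(1-\sum\eta_j\Bigr).
\]
The second term is $O(\Lambda r)$. The third vanishes where $\rho_Z\le r$. By
\eqref{bound}, both contribute only to the error term of the proposition.

By \eqref{close}, the first term contributes at least
$c_1\sup_{Y_{2s}}\phi-C\sum_jt/r^2$. By \eqref{small}, the supremum dominates
$s^{-2}\int_{Y_{2s}}\phi$. Finally, a path in $Z$ from $q_j$ to
$\partial B(q_j,r')$ meets a point with $\rho_Z=r$. On the intrinsic disc of radius
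$r/2$ about this point we have $\rho_Z\ge r/2$, and the integral of
$w_t(\rho_Z)$ over the disc is $\gtrsim t/r^2$. So $\sum_jt/r^2$ is also absorbed by
the error term.
\end{proof}

Next we compare $X$ with its slices. Put
\[
t=s^2,\qquad \ell=s\log(1/s),\qquad d=s\log^2(1/s).
\]
Let $q\in X$ with $\dist(q,\Sigma)\ge d$. We use an affine chart centred at $q$ in
which the Fubini--Study metric is Euclidean up to $O(|x|^2)$. Let $V$ be as in
Lemma \ref{fields}, and let $\pi:\C^N\to V$ be the orthogonal projection. For
$z\in V$ let $Z_z$ be the union of the components of $X\cap\pi^{-1}(z)$ which meet
$B(q,20\ell)$, with the Euclidean metric.

\begin{lemma}\label{slice}
The following holds as $s\to0$, uniformly in $q$.
\begin{enumerate}
\item The $Z_z$ are curves of degree at most $\deg X$ which are smooth in
$B(q,20\ell)$. In this ball the volume element of $M$ is $(1+o(1))\,dA_{Z_z}dz$, and
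$\rho_{Z_{\pi(p)}}(p)\gtrsim\rho_M(p)$.
\item Fix $\delta>0$. Let $p\in M\cap B(q,4\ell)$ with
$\delta s\le\rho_M(p)\le s/\delta$, and put $Z=Z_{\pi(p)}$. Then, uniformly in $p$,
\[
|A_Z(p)|=|A_M(p)|+o(s^{-1}),\qquad e_Z(t,p)=e_M(t,p)+o(s^{-2}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eps=\ell/d$, so that $\eps\to0$. Extend a real orthonormal basis
$v_1,\dots,v_{2n-2}$ of $V$ to vector fields $\xi_j$ by Lemma \ref{fields}. On
$X\cap B(q,20\ell)$ we have $\xi_j=v_j+O(\eps)$. So every tangent space there
contains $V$ up to an angle $O(\eps)$. This proves the first two assertions of 1,
the degree bound being B\'ezout's. The slice remains uniformly transversal on the
graph of radius $c\rho_M(p)$ about $p$, which gives the third.

Now let $p$ be as in 2. Rescaled by $1/s$, the graphs of radius $c\delta s$ about
$p$ form a precompact family. Each limit is invariant under translation along $V$.
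Hence $|A_Z|=|A_M|+o(s^{-1})$ and $S_Z=S_M+o(s^{-2})$ at $p$.

It remains to compare the heat kernels. Multiplying the $\xi_j$ by a matrix
$I+O(\eps)$ with Lipschitz constant $O(1/d)$, we arrange $\pi\xi_j=v_j$. On
\[
\Omega=(Z\cap B(p,\ell))\times\{\zeta\in V\mid|\zeta|<\ell\}
\]
define $\Phi(p',\zeta)\in M$ by following the flows of $\xi_1,\xi_2,\dots$
successively, starting at $p'$, for the times $\zeta_1,\zeta_2,\dots$. By Gronwall's
lemma, $\Phi(p',\zeta)-p'-\zeta$ has Lipschitz constant $O(\eps)$. Reversing the
flows shows that the image of $\Phi$ is open and contains $M\cap B(p,\ell/2)$. Thus
$\Phi$ identifies $\Omega$ with a neighborhood of $p$ in $M$, and the two metrics
agree up to a factor $1+O(\eps)$.

Rescale so that $s=1$, and fix $\tau_0>0$. Let $\tau\in[\tau_0,1]$. By \eqref{loc}
and $\ell/s\to\infty$, we may replace $H_M(\tau,p,p)$ and $H_{Z\times V}(\tau,p,p)$
by the Dirichlet kernels of $\Phi(\Omega)$ and $\Omega$, with an error $o(1)$. Both
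manifolds have bounded geometry at the scale $\delta$ near $p$. By \eqref{gauss} and
interior estimates, both kernels are therefore Lipschitz near $(p,p)$, with a
constant depending only on $\delta$ and $\tau_0$.

Test both heat operators on the normalized indicator function of a small intrinsic
ball of radius $\theta$ about $p$. By Lemma \ref{lip}, the two kernels differ at
$(p,p)$ by $O(\theta+\eps\theta^{-2n})$. Hence their difference tends to $0$.
By \eqref{bound}, the times $\tau\le\tau_0$ contribute $O(\tau_0\delta^{-4})$ to
both $e_M$ and $e_{Z\times V}=e_Z$. Since $\tau_0$ is arbitrary, 2 follows.
\end{proof}

\begin{theorem}\label{main}
Let $X\subset\CP^N$ be an irreducible normal variety of dimension $n\ge2$. Then
$J(t)=O(t^\delta)$ for some $\delta>0$, and
\[
|R(t)|\ \lesssim\ t^{1-n}\bigl(J(t)+t\bigr),\qquad 0<t\le1 .
\]
If $S\notin L^2(M)$, then $\bar R(t)\asymp J(t)$ as $t\to0$.
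\end{theorem}
\begin{proof}
We may assume that $X$ is singular. We have $R(t)=\int_ME_M(t,\cdot)$ and
$\bar R(t)=\int_Me_M(t,\cdot)$. All the upper bounds follow from \eqref{bound},
Proposition \ref{distr} and \eqref{J} by dyadic summation. It remains to bound
$\bar R$ from below when $a\le4$. Put $s=\sqrt t$.

\smallskip\noindent
{\bf (i) The case $a=4$.} The set $\{\rho\ge s\}$ is compact in $M$. Indeed, a limit
of the graphs about its points is a smooth $n$-dimensional piece of $X$, and $X$ is
locally irreducible. Let $\phi=\phi_0(\rho/s)$, where $\phi_0$ is a smooth function
rising from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. By Proposition \ref{distr}, each of
\[
s^{-2}\int_{\{\rho\le2s\}}\rho^{-2},\qquad s^2\int_{\{\rho\ge s\}}\rho^{-6},\qquad
\int\phi\,\Delta S=\int\langle d\phi,dS\rangle
\]
is $O(\log^k(1/s))$. Moreover $5S^2-2|\Ric|^2\ge2S^2-C$. Use \eqref{exp} for
$\phi E_M$ and \eqref{bound} for $(1-\phi)E_M$. This gives
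\[
t^{n-2}R(t)\ \ge\ c\int\phi S^2-C\log^k(1/s)
\ \ge\ c\int_{\{|A|\le1/s\}}S^2-C\log^k(1/s)\ \gtrsim\ \log^{k+1}(1/t).
\]
Integration in $t$ yields $\bar R(t)\gtrsim J(t)$.

\smallskip\noindent
{\bf (ii) The case $a<4$.} Let $I=s^{a-2}\log^k(1/s)$, so that $I\asymp J(t)$. Put
$U_\delta=\{\delta s\le\rho\le s/\delta\}$. Since $2<a<4$,
Proposition \ref{distr} gives
\begin{equation}\label{tails}
\int_Mw_t(\rho)\lesssim I,\qquad
\int_{M\setminus U_\delta}w_t(\rho)\le\omega(\delta)I,\qquad
\int_M\frac t{\max(\rho,Ls)^4}\lesssim L^{a-4}I .
\end{equation}
Here $1\le L\le1/2s$, and $\omega(\delta)\to0$ as $\delta\to0$, independently of $s$.
Also $\vol U_\delta\le C_\delta s^2I$.

Choose points $q_i\in X$ with $\dist(q_i,\Sigma)\ge d$ and functions $\phi_i\ge0$
supported in $B(q_i,2\ell)$, such that
\begin{itemize}
\item the $\phi_i$ have Lipschitz constants $O(1/\ell)$, and the balls
$B(q_i,4\ell)$ have bounded overlap;
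\item $\sum\phi_i\le1$, with equality outside $T=\{\dist(\cdot,\Sigma)<2d\}$.
\end{itemize}
Let $V_i$ and $Z_{i,z}$ be the subspace and the slices belonging to $q_i$. By
Lemma \ref{fields}, $\vol T\lesssim s^4\log^8(1/s)=o(s^2I)$. We claim that
\begin{equation}\label{fubini}
\bar R(t)=\sum_i\int_{V_i}\int_{Z_{i,z}}\phi_i\,e_{Z_{i,z}}(t,\cdot)\,dA\,dz+o(I).
\end{equation}
By \eqref{bound} and Lemma \ref{slice},\,1, the integrands on both sides are
$\lesssim w_t(\rho_M)$. So $M\setminus U_\delta$ contributes $O(\omega(\delta)I)$ to
either side. For fixed $\delta$, the set $T\cap U_\delta$ contributes $o(I)$. On
$U_\delta\setminus T$ the two sides agree up to $o(I)$ by Lemma \ref{slice}. Letting
first $s\to0$ and then $\delta\to0$ proves \eqref{fubini}.

Apply Proposition \ref{curve} to each slice, with a fixed $L$. Since
$\rho_{Z_{i,z}}\gtrsim\rho_M$, the estimates \eqref{tails} show that the error terms
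add up to at most $C(Ls/\ell+L^{a-4})I$.

For the main terms consider
\[
G=\{|A_M|\ge1/s,\ \rho_M\ge\delta_0s\}\setminus T .
\]
If $\delta_0$ is fixed and small, Proposition \ref{distr} gives
$\vol G\gtrsim s^2I$. We have $G\subset U_{\delta_0}$. So by Lemma \ref{slice},\,2,
the slices satisfy $|A_{Z_{i,z}}|\ge1/2s$ on $G$, and hence $\rho_{Z_{i,z}}\le2s$.
The main terms therefore add up to at least $cI$, with $c$ independent of $L$.
Altogether
\[
\bar R(t)\ \ge\ \bigl(c-CL^{a-4}-o(1)\bigr)I .
\]
We choose $L$ large and obtain $\bar R(t)\gtrsim J(t)$.
\end{proof}

\section{Application to the inverse spectral problem}
By Theorem \ref{main}, $R(t)=o(t^{1-n})$. Hence the spectrum determines $n$,
$\vol M$, $\int_MS$, and the function $R$.

\begin{theorem}\label{hear}
Let $X\subset\CP^N$ be an irreducible normal variety of dimension $n\ge2$.
\begin{enumerate}
\item $R(t)=O(t^{2-n})$ if and only if $S\in L^2(M)$. If $S\notin L^2(M)$, the
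spectrum determines the numbers $a$ and $k$ in
$\vol\{|S|\ge s^{-2}\}\asymp s^a\log^k(1/s)$.
\item If $\Sing X$ has codimension two, then $X$ is not isospectral to any closed
Riemannian manifold.
\item A normal projective surface is smooth if and only if $R(t)$ is bounded as
$t\to0$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $S\in L^2$, then $J(t)=O(t)$ and so $R(t)=O(t^{2-n})$. Otherwise
$\bar R(t)/t\asymp J(t)/t\to\infty$, which excludes this bound, and \eqref{J}
recovers $a$ and $k$ from $\bar R$. This proves 1.

An isospectral closed manifold would have dimension $2n$ and the same first two
heat coefficients. This would force $R(t)=O(t^{2-n})$. But $S\notin L^2$ by
Proposition \ref{distr}, which proves 2. Assertion 3 follows, since the singular
points of a normal surface have codimension two.
\end{proof}

The pair $(a,k)$ depends only on the analytic type of the singularities. Indeed, a
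change of the local embedding alters the metric and $1+|A|$ by bounded factors.

As an example, consider the singularity $A_{m-1}$, given by $f=xy-z^m=0$ with
$m\ge2$. It contains a horn of order $\alpha=m/2$: the slice at height $z$ has a
neck of size $|z|^\alpha$. Put $v=(x,y)$. On the surface we have
$|z|^m\lesssim|v|^2$ and $|df|\asymp|v|$, and hence $|A|\lesssim1/|v|$. So
$\{|A|\ge1/s\}$ lies in $\{|v|\lesssim s,\ |z|\lesssim s^{2/m}\}$, a set of volume
$\lesssim s^{2+4/m}$.

Conversely, evaluate the Hessian of $f$ on the tangent vector $(x,-y,0)$. This
shows that $|A|\asymp|z|^{-m/2}$ where $|x|\asymp|y|$, and gives the matching lower
bound for the volume. Thus $a=2+4/m$ and $k=0$, and Theorem \ref{main} yields

\begin{cor}
Let $X$ be a singular projective surface all of whose singularities are of type
$A_{m-1}$ for various $m$. Let $\alpha$ be the largest value of $m/2$. Then
$\bar R(t)\asymp t^{1/\alpha}$ if $\alpha>1$, and $\bar R(t)\asymp t\log(1/t)$ if
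$\alpha=1$. In particular, the spectrum determines the order of the sharpest horn.
\end{cor}

\begin{thebibliography}{FWW}\small
\bibitem[Be]{Be} R.~Berman, From Monge--Amp\`ere equations to envelopes and
geodesic rays in the zero temperature limit, Math.\ Z.\ 291 (2019).
\bibitem[B]{B} J.~Br\"uning, The signature theorem for manifolds with metric horns,
Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1996).
\bibitem[BL]{BL} J.~Br\"uning, M.~Lesch, On the spectral geometry of algebraic
curves, J.\ Reine Angew.\ Math.\ 474 (1996).
\bibitem[Che]{Che} J.~Cheeger, Spectral geometry of singular Riemannian spaces,
J.\ Differential Geom.\ 18 (1983).
\bibitem[CY]{CY} J.~Cheeger, S.-T.~Yau, A lower bound for the heat kernel,
Comm.\ Pure Appl.\ Math.\ 34 (1981).
\bibitem[CLR]{CLR} G.~Comte, J.-M.~Lion, J.-P.~Rolin, Nature log-analytique du
volume des sous-analytiques, Illinois J.\ Math.\ 44 (2000).
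\bibitem[FWW]{FWW} S.~Fischetti, L.~Wallis, T.~Wiseman, What spatial geometries do
$(2+1)$-dimensional quantum field theory vacua prefer?, Phys.\ Rev.\ Lett.\ 120 (2018).
\bibitem[GS]{GS} J.~Gell-Redman, J.~Swoboda, Spectral and Hodge theory of `Witt'
incomplete cusp edge spaces, arXiv:1509.06359.
\bibitem[Gi]{Gi} P.~Gilkey, Invariance Theory, the Heat Equation, and the
Atiyah--Singer Index Theorem, 2nd ed., CRC Press, 1995.
\bibitem[GL]{GL} D.~Grieser, M.~Lesch, On the $L^2$-Stokes theorem and Hodge theory
for singular algebraic varieties, Math.\ Nachr.\ 246/247 (2002).
\bibitem[Gr]{Gr} A.~Grigor'yan, Gaussian upper bounds for the heat kernel on
arbitrary manifolds, J.\ Differential Geom.\ 45 (1997).
\bibitem[La]{La} R.~Langevin, Courbure et singularit\'es complexes,
Comment.\ Math.\ Helv.\ 54 (1979).
\bibitem[LP]{LP} M.~Lesch, N.~Peyerimhoff, On index formulas for manifolds with
metric horns, Comm.\ Partial Differential Equations 23 (1998).
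\bibitem[LT]{LT} P.~Li, G.~Tian, On the heat kernel of the Bergmann metric on
algebraic varieties, J.\ Amer.\ Math.\ Soc.\ 8 (1995).
\bibitem[MS]{MS} J.~H.~Michael, L.~M.~Simon, Sobolev and mean-value inequalities on
generalized submanifolds of $\mathbb R^n$, Comm.\ Pure Appl.\ Math.\ 26 (1973).
\bibitem[Mo]{Mo} T.~Mostowski, Lipschitz equisingularity, Dissertationes Math.\ 243 (1985).
\bibitem[OPS]{OPS} B.~Osgood, R.~Phillips, P.~Sarnak, Extremals of determinants of
Laplacians, J.\ Funct.\ Anal.\ 80 (1988).
\bibitem[Pa]{Pa} A.~Parusi\'nski, Lipschitz stratification of subanalytic sets,
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 27 (1994).
\bibitem[Pl]{Pl} D.~A.~Pliakis, Small time heat expansion of the Laplacian on an
analytic hypersurface with an isolated singularity, arXiv:2207.06164.
\bibitem[Su]{Su} A.~Suleymanova, On the spectral geometry of manifolds with conic
singularities, arXiv:1710.05355.
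\end{thebibliography}
\end{document}
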